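\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand\Pat{\operatorname{Pat}}
\newcommand\osc{\operatorname{osc}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathcal{Z}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Increasing subsequences and $\beta$-shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a real number $\beta>1$, the relative order of the first $n$ points of a random orbit of the map $x\mapsto\beta x \bmod 1$ is a permutation of length $n$. Only exponentially many permutations arise in this way. We prove that, nevertheless, the length of the longest increasing subsequence has Tracy--Widom fluctuations of order $n^{1/6}$ around $2\sqrt n$. In fact, any fixed number of rows of the Robinson--Schensted shape can be coupled with those of a uniform permutation with an expected error of only $n^{o(1)}$. The same holds for every mixing piecewise expanding interval map whose invariant density is bounded away from zero, and for the logistic map $4x(1-x)$.
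\end{abstract}

\section{Introduction}

Order patterns separate deterministic sequences from random ones. An independent sequence with a continuous law displays all $n!$ patterns of length $n$, whereas the orbits of a piecewise monotone map display only exponentially many~\cite{BKP}. The patterns that occur were described for shifts in~\cite{AEK,Eli1} and for $\beta$-shifts in~\cite{Eli}. One may then ask which statistics of a typical realized permutation reveal its origin.

The length of the longest increasing subsequence is a natural test. For a uniform permutation, Baik, Deift and Johansson~\cite{BDJ} proved that it equals $2\sqrt n$ plus $n^{1/6}$ times a variable that converges to the Tracy--Widom law. This has been extended to other models, such as conjugation-invariant permutations with few cycles~\cite{Kam}. For orbits, irrational rotations were treated by Boyd and Steele~\cite{BS}. The closest work to ours is that of Iwao, Nakamura and Nakano~\cite{INN}, who recently studied the growth of the longest increasing subsequence for the doubling and tent maps. To our knowledge, the limit law of the fluctuations has not been established for any chaotic map.

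We determine it for all $\beta$-shifts, and for a general class of expanding maps. Our main result, Theorem~\ref{th:main}, is much more precise than a limit law. It says that orbits and uniform permutations can be coupled so that the two lengths agree up to $n^{o(1)}$.

The sequence of iterates is not a strongly mixing process, because its first term determines all the others. Passing to a process with short-range dependence does not by itself solve the problem. For example, if we take $n/2$ independent values and follow each one by a slightly larger copy, the leading term becomes $2\sqrt{2n}$. The geometry of the map has to be used.

Our first step resembles the method of Elizalde~\cite{Eli}: read the pattern by comparing the suffixes of a word, and treat separately the comparisons that run along a periodic word. We use none of his theorems. In our setting, logarithmically many letters settle every comparison, and two iterates that are close both in time and in value must follow a periodic word. We then replace the iterates gradually with independent values. An error occurs only when two dependent iterates both lie near almost optimal subsequences. We show that such subsequences occupy only $n^{o(1)}$ locations at any time, and that these locations move with speed close to $1$. The image of such a location under a periodic branch moves with a different speed, so it rarely meets another one.

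Several of our tools are borrowed. The replacement is a Lindeberg interpolation (see~\cite{Cha}) with dependency neighborhoods as in Chen's method~\cite{Chen}. Decompositions into small boxes appear in~\cite{DZ}, and the use of curvature to straighten optimal subsequences appears in~\cite{Joh1}. Proposition~\ref{prop:few} uses an exchangeable pair in the sense of Stein, and the iteration in Lemma~\ref{lem:cross} resembles that of Guth~\cite{Guth}.

Section~\ref{sec:back} contains the definitions and the main theorem. In Section~\ref{sec:words} we pass from orbits to words and set up the interpolation. Section~\ref{sec:rect} gives a rough estimate for all rectangles, which we use in Section~\ref{sec:comp} to show that almost optimal subsequences are straight and scarce. The proof is completed in Section~\ref{sec:proof}, and Section~\ref{sec:ex} gives examples.

\section{Background and notation}\label{sec:back}

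We write $|S|$ for the Lebesgue measure of $S$. The letters $C$ and $c$ denote positive constants that do not depend on $n$ and may change from line to line.

\subsection{Patterns and their shapes}

If the points $x,f(x),\dots,f^{n-1}(x)$ are distinct, $\Pat(x,f,n)$ denotes the permutation with the same relative order. Let $\lambda_1(\pi)\ge\lambda_2(\pi)\ge\cdots$ be the row lengths of the Robinson--Schensted shape of a permutation $\pi$. By Greene's theorem~\cite{Gre}, $\lambda_1+\dots+\lambda_\nu$ is the largest total length of $\nu$ disjoint increasing subsequences. Throughout, $\sigma_n$ is a uniform permutation of length $n$.

\begin{theorem}[\cite{BDJ,BOO,Joh2,Oko}]\label{th:BDJ}
For fixed $d$, the variables $n^{-1/6}(\lambda_j(\sigma_n)-2\sqrt n)$, $1\le j\le d$, converge jointly in law to the $d$ largest points of the Airy point process. For $j=1$ the limit $\chi$ has the GUE Tracy--Widom law, and all moments converge.
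\end{theorem}

\subsection{$\beta$-shifts and expanding maps}

\begin{definition}
A map $f:[0,1]\to[0,1]$ is a \emph{mixing expanding map} if
\begin{enumerate}
\item $[0,1]$ is partitioned into finitely many intervals, on the interior of each of which $f$ has a $C^2$ extension to the closure with $|f'|\ge\alpha>1$;
\item $f$ has a mixing invariant probability measure $\mu$ with a density $\rho$ bounded away from zero.
\end{enumerate}
\end{definition}

Let $q$ be the number of intervals. The \emph{word} of $x$ is $w_1w_2\dots$, where $w_i$ names the interval containing $f^{i-1}(x)$. Prescribing $w_1\dots w_k$ defines an interval of length at most $\alpha^{-k}$, called a \emph{cylinder}. Let $\ZZ_k$ be the set of these cylinders, with endpoints ignored, and let $Q_Z=\inf_Z|(f^k)'|$ for $Z\in\ZZ_k$.

The main example is $f(x)=\beta x\bmod 1$, which satisfies (ii) for every real $\beta>1$ by~\cite{Ren,Rok}. Here the word of $x$ is its $\beta$-expansion, $f$ acts on words as the $\beta$-shift, and points compare as their words do lexicographically.

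Let $P$ be the transfer operator of $f$ with respect to Lebesgue measure, and let $\|\psi\|$ be the sum of the variation and the supremum norm of a function $\psi$.

\begin{theorem}[\cite{LY,HK,Ryc}]\label{th:mix}
For a mixing expanding map, $\rho$ has bounded variation, and there is $\theta<1$ such that, for all $k$ and $\psi$,
$$\sum_{Z\in\ZZ_k}\|P^k(\psi1_Z)\|\le C\|\psi\|,\qquad \Big\|P^k\psi-\rho\int\psi\Big\|\le C\theta^k\|\psi\|.$$
\end{theorem}

Taking $\psi=1$ in the first inequality gives
\begin{equation}\label{eq:Q}
\sum_{Z\in\ZZ_k}Q_Z^{-1}\le C.
\end{equation}
Applying the second one to the functions $P^k(\rho1_Z)$, and then the first, gives
\begin{equation}\label{eq:mix}
\sum_{Z\in\ZZ_k}\|P^{k+j}(\rho1_Z)-\mu(Z)\rho\|\le C\theta^j.
\end{equation}
Thus, under $\mu$, the prefix $w_1\dots w_k$ and the point $f^{k+j}(x)$ are independent up to an error $C\theta^j$ in total variation.

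We can now state our result.

\begin{theorem}\label{th:main}
Let $f$ be a mixing expanding map, let $x$ be random with a density of bounded variation, and let $\pi_n=\Pat(x,f,n)$. Fix $d\ge1$ and $\delta>0$.
\begin{enumerate}
\item There is a coupling with $\E\sum_{j=1}^d|\lambda_j(\pi_n)-\lambda_j(\sigma_n)|=O(n^\delta)$.
\item There is a coupling with $\PP\big(|\lambda_1(\pi_n)-\lambda_1(\sigma_n)|>n^\delta\big)=O(n^{-7})$.
\end{enumerate}
\end{theorem}

Taking $\delta<1/6$ and using Theorem~\ref{th:BDJ}, we obtain the following.

\begin{corollary}\label{cor:TW}
The variables $n^{-1/6}(\lambda_j(\pi_n)-2\sqrt n)$, $1\le j\le d$, converge jointly in law to the $d$ largest points of the Airy point process. Moreover,
$$\E\lambda_1(\pi_n)=2\sqrt n+(\E\chi+o(1))n^{1/6},\qquad \operatorname{Var}\lambda_1(\pi_n)=(\operatorname{Var}\chi+o(1))n^{1/3}.$$
\end{corollary}

\section{From orbits to words}\label{sec:words}

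In this section we locate the dependence between nearby iterates, and we connect the orbit to an independent sequence. Until the last step of the proof, $x$ has law $\mu$. Let $F(x)=\mu([0,x])$, which is increasing and bi-Lipschitz, and put
$$g=F\circ f\circ F^{-1},\qquad U_i=F(f^{i-1}(x)).$$
The $U_i$ are uniform on $[0,1]$, they satisfy $U_{i+k}=g^k(U_i)$, and their pattern is $\pi_n$.

\subsection{Periodic words}

If two suffixes at distance $k$ share a long prefix, that prefix has period $k$. The next lemma is the quantitative form of this remark, with one interval for each period $w_1\dots w_k$.

\begin{lemma}\label{lem:per}
The following hold, with constants independent of $k\ge1$ and $Z\in\ZZ_k$.
\begin{enumerate}
\item For $\eta>0$, the set $\{u\in F(Z):|g^k(u)-u|\le\eta\}$ lies in an interval of length $C\eta/Q_Z$. Consequently, $\PP(|U_{i+k}-U_i|\le\eta)\le C\eta$.
\item If $u,u'\in F(Z)$ are both moved by at most $c$ under $g^k$, then
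$$|(g^k(u)-u)-(g^k(u')-u')|\ge c|u-u'|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
On $Z$, the function $f^k(x)-x$ is monotone, and its derivative has absolute value at least $(1-1/\alpha)Q_Z$. Together with~\eqref{eq:Q}, this proves (i).

For (ii), note that $(g^k)'(F(x))=(f^k)'(x)\rho(f^k(x))/\rho(x)$ almost everywhere. This is negative if $f^k$ decreases on $Z$, and it is at least $2$ if $f^k$ increases and $k$ is large. Only finitely many pairs $(k,Z)$ remain. For these, extend $f^k$ continuously to the closure of $Z$. If it has no fixed point there, the claim is vacuous for small $c$. Otherwise it has a unique fixed point $p$, and $x$ and $f^k(x)$ lie on the same side of $p$. Since $\rho$ has positive one-sided limits, $\rho(f^k(x))/\rho(x)\to1$ as $x\to p$. Hence $(g^k)'\ge(1+\alpha)/2$ near $F(p)$, and for small $c$ this neighborhood contains $u$ and $u'$.
\end{proof}

In particular, $\pi_n$ is almost surely defined.

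Let $K=\lceil C_0\log n\rceil$, with $C_0$ so large that $\alpha^{-K},\theta^K\le n^{-30}$. Given $x$, choose each $Y_i$ independently and uniformly in $F(Z)$, where $Z$ is the cylinder of $w_i\dots w_{i+K-1}$. Then $Y_i$ is uniform on $[0,1]$, and $|Y_i-U_i|\le Cn^{-30}$. By Lemma~\ref{lem:per}(i), the pattern of $Y_1,\dots,Y_n$ equals $\pi_n$ with probability $1-O(n^{-28})$.

\subsection{The interpolation}

Let $V_1,\dots,V_n$ be uniform on $[0,1]$ and independent of each other and of everything else. For $s\in[0,1]$, toss independent coins, and let $X_i=V_i$ with probability $s$ and $X_i=Y_i$ otherwise. Put
$$\ell=\sqrt n,\qquad t_i=(i-\tfrac12)/\ell,\qquad \omega=\{(t_i,\ell X_i):1\le i\le n\}\subset[0,\ell]^2.$$
We call the two coordinates \emph{time} and \emph{height}, and we call $i$ the \emph{index} of the point. On this scale, $g^k$ becomes $\varphi_k(y)=\ell g^k(y/\ell)$. An event holds \emph{typically} if its probability is $1-O(n^{-10})$, uniformly in $s$. We always assume that $n$ is large.

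Repeated use of~\eqref{eq:mix} gives the following.

\begin{lemma}\label{lem:ind}
Consider intervals of indices at mutual distances at least $D\ge2K$. The collections of variables $X_i,Y_i,V_i$ on the different intervals are independent, up to an error $Cn\theta^{D-K}=O(n^{-29})$ in total variation.
\end{lemma}

Let $\omega_i$, $\omega_i'$ and $\omega_i''$ be obtained from $\omega$ by deleting the points whose index is within distance $0$, $2K$ and $4K$ of $i$, respectively. For a bounded function $\Phi$ of point sets, and with $p=(t_i,\ell u)$, define
$$\Delta_i(u)=\Phi(\omega_i\cup\{p\})-\Phi(\omega_i)-\Phi(\omega_i'\cup\{p\})+\Phi(\omega_i').$$

\begin{lemma}\label{lem:interp}
We have
$$\Big|\frac{d}{ds}\E\Phi(\omega)\Big|\le\sum_{i=1}^n\E\big(|\Delta_i(Y_i)|+|\Delta_i(V_i)|\big)+O(n^{-28}\sup|\Phi|).$$
\end{lemma}

\begin{proof}
The derivative equals $\sum_i\E[\Phi(\omega_i\cup\{(t_i,\ell V_i)\})-\Phi(\omega_i\cup\{(t_i,\ell Y_i)\})]$. With $\omega_i'$ in place of $\omega_i$, the $i$th term would be $O(n^{-29}\sup|\Phi|)$, by Lemma~\ref{lem:ind} and because $Y_i$ and $V_i$ have the same law. The two versions of this term differ by $\E[\Delta_i(V_i)-\Delta_i(Y_i)]$.
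\end{proof}

\section{Chains in a rectangle}\label{sec:rect}

A \emph{chain} is a set of points that increases in both coordinates. It is \emph{sparse} if any two of its indices differ by more than $10K$. In this section we estimate the longest chain in every rectangle. From now on, $\tau=1/400$ and $R=n^\varepsilon$, where the small constant $\varepsilon>0$ will be chosen in Section~\ref{sec:proof}.

\begin{proposition}\label{prop:rect}
Typically, for every $r\in[R,2\ell]$ and every rectangle in $[0,\ell]^2$ of width $a\le r$ and height $b\le r$, the following hold.
\begin{enumerate}
\item Every chain of $\omega$ in the rectangle has at most $2\sqrt{ab}+r^{1-2\tau}$ points.
\item After the removal of any set of at most $3dr$ points, the rectangle contains a sparse chain with at least $2\sqrt{ab}-r^{1-2\tau}$ points.
\end{enumerate}
\end{proposition}

We begin with a crude bound.

\begin{lemma}\label{lem:crude}
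Typically, every rectangle with integer corners and area $A\ge1$ contains at most $A\log^3n$ points, and no chain of more than $\sqrt A\log^3n$ points.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ind}, we may treat the $X_i$ in one residue class modulo $2K$ as independent. The class puts $m$ points in the rectangle with probability at most $(CA/m)^m$, and a chain of $m$ points with probability at most $(CA/m^2)^m$. Take $m=\lceil A\log n\rceil$ and $m=\lceil\sqrt A\log n\rceil$, respectively, and sum over the classes and rectangles.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rect}]
Let $u=\lfloor r^{1/20}\rfloor$, which exceeds every fixed power of $\log n$. We prove both parts with the smaller error $O(ru^{-1/8})$, so we may assume that $r$ and the corners are integers.

Cut the square into vertical slabs of width $u$ and horizontal rows of height $1$. A \emph{box} is the intersection of a slab with a union of consecutive rows. By Lemma~\ref{lem:per}(i), the set
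$$E=\{y:|\varphi_k(y)-y|\le2u^2\text{ for some }1\le k\le2K\}$$
has measure $O(Ku^2)$. A row is \emph{exceptional} if $E$ has measure more than $u^{-11}$ in it. There are at most $u^{14}$ such rows. A box is \emph{ordinary} if its height is at most $u^2$ and it uses no exceptional row. An ordinary box of area $A$ is \emph{good} if
\begin{itemize}
\item the length of its longest chain is within $u^{7/8}$ of $2\sqrt A$, and
\item the indices of its points are more than $10K$ away from each other and from the first index of the slab.
\end{itemize}
Otherwise it is \emph{bad}.

We claim that an ordinary box is bad with probability $O(u^{-7})$. Suppose first that $s=1$. The number of points in the box is binomial with mean $A+O(1)$, where $A\le u^3$, and their pattern is uniform. By the convergence of moments in Theorem~\ref{th:BDJ}, the difference between the longest chain and $2\sqrt A$ has $j$th moment $O(u^{j/2})$ for every fixed even $j$. So the first condition fails with probability $O(u^{-7})$. The second fails with probability $O(Ku^5/\ell)=O(u^{-7})$.

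For general $s$, apply Lemma~\ref{lem:interp} to the indicator that the box is bad. A term $\Delta_i$ vanishes unless the box contains the added point and another point with index within $2K$ of $i$. There are $O(Ku\ell)$ such pairs of indices. If one of the two values is a $V$, the probability is at most $(u^2/\ell)^2$. If both are $Y$'s, then $\ell U_j\in E$ for the earlier index $j$, and the probability is $O(u^2u^{-11}/\ell)$. The sum is $O(u^{-7})$, which proves the claim.

Now let $m=\lceil r/u^2\rceil$. Consider sequences of $m$ ordinary boxes that meet a given rectangle, lie in distinct slabs of the same parity, and have nondecreasing lower edges. Choosing the slabs, the lower edges and the heights shows that there are at most
$$(Cr/(um))^m(Cr/m)^mu^{2m}\le(Cu^5)^m$$
such sequences. Slabs of the same parity may be treated as independent, by one application of Lemma~\ref{lem:ind} for each $r$ and each parity. Then some sequence consists of bad boxes with probability at most $(C/u^2)^m$. So typically, for all $r$ and all rectangles, any sequence of boxes in distinct slabs with nondecreasing lower edges has at most $2m$ bad boxes meeting the rectangle. Assume this, and the conclusion of Lemma~\ref{lem:crude}.

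For (i), enclose the part of the chain in each slab in the smallest possible box. There are $O(r/u)$ boxes, and their heights satisfy $\sum b_j\le b+O(r/u)$. By the Cauchy--Schwarz inequality, the good boxes contribute at most
$$\sum_j\big(2\sqrt{ub_j}+u^{7/8}\big)\le2\sqrt{ab}+O(ru^{-1/8}).$$
The other boxes are of three kinds. There are $O(r/u^2)$ bad ones, each of height at most $u^2$. There are $O(r/u^2)$ of height more than $u^2$, with total height $O(r)$. The rest lie within $u^2$ of an exceptional row, so their total height is $O(u^{16}+r/u)=O(r/u)$. For each kind, Cauchy--Schwarz gives $\sum\sqrt{ub_j}=O(ru^{-1/2})$. Lemma~\ref{lem:crude} now proves (i).

For (ii) we may assume $a,b>r/u$, since otherwise $\sqrt{ab}\le ru^{-1/2}$. Then $b'=\lfloor ub/a\rfloor$ lies in $[1,u^2]$. Number the full slabs of the rectangle, and cut it into horizontal bands of height $b'$. For each $0\le k<u$, take the boxes formed by slab $j+k$ and band $j$, for $1\le j\le a/u-u-2$. All but $u^{14}+2m$ of them are good. The longest chains of the good ones join to form a sparse chain with at least
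$$(a/u-u-3-u^{14}-2m)\big(2\sqrt{ub'}-u^{7/8}\big)\ge2\sqrt{ab}-O(ru^{-1/8})$$
points. These $u$ chains are disjoint, so one of them contains at most $3dr/u$ of the removed points.
\end{proof}

\section{Competitive chains}\label{sec:comp}

Near a short periodic word, an orbit can contribute many points to a chain in a few steps. It is convenient to forbid this for now. Fix an integer $h\ge30$, and let $H=2dh$. A chain is \emph{admissible} if it has at most $h$ points among any $10K$ consecutive indices. For $1\le\nu\le d$, a \emph{$\nu$-family} is a list of $\nu$ disjoint, possibly empty, admissible chains. Its \emph{size} is its total number of points, and $L_\nu(\omega)$ is the largest size of a $\nu$-family in $\omega$.

\begin{definition}
A $\nu$-family in $\omega$ is \emph{competitive} if its size is at least $L_\nu(\omega)-H$. A chain is \emph{competitive} if it belongs to a competitive $\nu$-family for some $\nu\le d$.
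\end{definition}

Joining $(0,0)$, the points of a chain and $(\ell,\ell)$ by segments gives the graph of an increasing function $\gamma$, the \emph{curve} of the chain. A \emph{gap} is the rectangle spanned by one of these segments.

\subsection{Straightness}

\begin{lemma}\label{lem:straight}
Assume the conclusion of Proposition~\ref{prop:rect}. Then all gaps of a competitive chain have sides at most $4R$, and its curve satisfies
\begin{equation}\label{eq:straight}
|(\gamma(t)-t)-(\gamma(t')-t')|\le C(|t-t'|^{1-\tau}+R).
\end{equation}
The chain has $O(w)$ points in any horizontal or vertical strip of width $w\ge R$. The same holds for the chains of a largest $\nu$-family when admissibility is not required.
\end{lemma}

\begin{proof}
Parametrize the curve by $v=t+y\in[0,2\ell]$, and let $D(v)=y-t$. Suppose that $D$ has average slope $m$ on an interval $I$ of length $r\ge R$. The corresponding piece of the curve spans a rectangle with $2\sqrt{ab}=r\sqrt{1-m^2}$.

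Each of the other chains of the family has at most $3r$ points in this rectangle. Take a sparse chain avoiding them, as in Proposition~\ref{prop:rect}(ii), drop its first and last points, and substitute it for our piece. The result is again a $\nu$-family. Therefore our piece has at least $r\sqrt{1-m^2}-O(r^{1-2\tau})$ points.

Let $m\pm\xi$ be the average slopes on the two halves of $I$. The second derivative of $\sqrt{1-m^2}$ is at most $-1$. So Proposition~\ref{prop:rect}(i), applied to each half, shows that the piece has at most
$$r\sqrt{1-m^2}-r\xi^2/2+O(r^{1-2\tau})$$
points. Hence $\xi=O(r^{-\tau})$.

The average slope on $[0,2\ell]$ is $0$. Summing a geometric series, the average slope on each dyadic subinterval of length $r\ge R$ is $O(r^{-\tau})$. Since $D$ is $1$-Lipschitz, a dyadic decomposition gives $|D(v)-D(v')|\le C(|v-v'|^{1-\tau}+R)$. This forces $|v-v'|\le4|t-t'|+CR$, and~\eqref{eq:straight} follows.

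By the lower bound above, every dyadic interval of length in $[R,2R)$ contains a point of the chain, which bounds the gaps. The bound for strips follows from~\eqref{eq:straight} and Proposition~\ref{prop:rect}(i). The argument is unchanged if admissibility is dropped.
\end{proof}

\subsection{Scarcity}

The next result is the central estimate of the paper.

\begin{proposition}\label{prop:few}
There is a constant $A$, depending only on $d$ and $h$, such that the following holds typically if $\varepsilon$ is small enough. For every $t$, the values $\gamma(t)$ of the curves of all competitive chains can be covered by $R^A$ unit intervals.
\end{proposition}

The idea is to resample a small fraction of the points. If there were many competitive chains, many of them would be improved. Read backwards, this says that the resampling destroys many prescribed chains at once, which is unlikely.

Cut $[0,\ell]^2$ into new vertical slabs, of widths between $R^2$ and $2R^2$, and cut each slab into \emph{cells} of height $R^3$. The \emph{region} of a cell consists of the cell and its neighbors in the slab. The \emph{home} of a chain in a slab is the cell where its curve enters. By~\eqref{eq:straight}, the curve of a competitive chain stays in the region of its home while it crosses the slab. Let $\kappa=R^{-9}$. We first check that there is room to insert points.

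\begin{lemma}\label{lem:fat}
Typically, every competitive chain has, inside every slab, a gap with both sides at least $\kappa$.
\end{lemma}

\begin{proof}
Call a pair of points \emph{thin} if their times or their heights differ by less than $\kappa$. For independent values, the expected number of thin pairs in a region is $O(R^8\kappa)=O(1/R)$. Let $m=\lceil12/\varepsilon\rceil$. By Lemma~\ref{lem:ind}, the probability that a given region contains $m$ thin pairs whose $2m$ indices are at mutual distances at least $R$ is at most $(C/R)^m+Cn^{2m+1}\theta^{R-K}$. So typically no region does.

Call a gap \emph{long} if its width is at least $R/\ell$. A competitive chain has $O(R^2)$ points in the slab, so its other gaps have total width $o(1)$ there. Since all gaps have width at most $4R$, at least $cR$ long gaps lie inside the slab. If we take every second long gap, the indices of the endpoints are at mutual distances at least $R$. Hence one of these pairs of endpoints is not thin.
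\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
Fix a slab and $\nu\le d$, and let $N=R^{26H+38}$, ignoring rounding. Let $\mathcal E$ be the event that the conclusions of Proposition~\ref{prop:rect} and Lemmas~\ref{lem:crude} and~\ref{lem:fat} hold, and that the chains of competitive $\nu$-families have more than $d\cdot d!\,(20dN)^d$ different homes in the slab. It suffices to show that $\PP(\mathcal E)=O(n^{-29})$. A union bound over slabs and over $\nu$ then gives the result with $A=d(26H+38)+4$.

\emph{Resampling.} Cut the indices of the slab into blocks of length $10K$, leaving any remainder aside. Select each block independently with probability $p=R^{-7}$, independently of $\omega$. Keep the $X_i$ outside the selected blocks, and draw those inside afresh from their joint conditional law given the kept ones. Call the result $\tilde\omega$. For every selection, $\tilde\omega$ has the law of $\omega$, so the selection is also independent of $\tilde\omega$.

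For a set $S$ of at most $R^6$ indices, an \emph{$S$-system} is a list of $R^{11}$ $\nu$-families in $\tilde\omega$, each with at most $R^3$ points in the slab, no two of which share a point of the slab with index outside $S$. Let $\mathcal F$ be the event that, for some $S$ meeting no selected block, there is an $S$-system all of whose families have size greater than $L_\nu(\omega)$.

\emph{The event $\mathcal F$ is unlikely.} Fix $S$ and condition on $\tilde\omega$. If an $S$-system exists, choose one whose smallest family is as large as possible. If $S$ witnesses $\mathcal F$, no family of the chosen system is contained in $\omega$. So each of them has a point in a selected block, and the index of this point is outside $S$.

To each family associate the blocks that contain its points with index outside $S$. A family has at most $R^3$ associated blocks, and a block is associated to at most $10K$ families. We can therefore choose $R^7$ families with disjoint sets of associated blocks. Each of these sets contains a selected block with probability at most $pR^3\le1/2$, independently. Summing over $S$,
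\begin{equation}\label{eq:F}
\PP(\mathcal F)\le(n+1)^{R^6}2^{-R^7}=O(n^{-29}).
\end{equation}

\emph{The event $\mathcal E$ makes $\mathcal F$ likely.} Fix $\omega\in\mathcal E$. Each competitive $\nu$-family has a set of at most $d$ homes, and more than $d!\,(20dN)^d$ different sets occur. By the sunflower lemma~\cite{ER}, some $20dN$ of them have all pairwise intersections equal to one set, the \emph{kernel}. Call the rest of each set its \emph{petal}. A region overlaps at most four other regions. So we can greedily keep $N$ families with nonempty petals, such that the regions of the cells in each petal are disjoint from those of the other petals and of the kernel.

Let $S$ be the set of indices of all the points in the regions of the kernel. It has at most $R^6$ elements by Lemma~\ref{lem:crude}. Inside the slab, the $N$ families have $O(R^2)$ points each, and they are disjoint outside $S$.

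In each family, mark a chain with its home in the petal, and take the gap given by Lemma~\ref{lem:fat}. Inside the gap, place $2H+3$ consecutive squares of side $\kappa'=\kappa/(2H+3)$ along a diagonal. Call the $H+1$ even-numbered ones \emph{targets}. All the targets are disjoint. Since $\kappa'\ell>10K$, adding one point from each of its targets to a marked chain leaves it admissible.

Say that a family \emph{survives} if none of its points is in a selected block. By Markov's inequality, with probability $1-O(1/R)$, at least $N/2$ families survive and $S$ meets no selected block. Call a block \emph{free} if it meets neither $S$ nor any of the $N$ families. At most $R^6+NR^3$ blocks are not free. So, for small $\varepsilon$, the time range of each target contains the central index of at least $\kappa'\ell/(20K)$ free blocks.

By Lemma~\ref{lem:ind}, the new values at the centers of the selected blocks are independent, uniform, and independent of the kept values, up to an error $O(n^{-29})$. Given the kept values and the selection, they are independent of $\omega$. At a total cost of $O(n^{-29})$ in probability, we may thus treat them as independent uniform variables given $\omega$ and the selection.

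Condition also on which of the blocks that are not free are selected. Each target receives the new central point of some selected free block with probability at least $cp\kappa'^2/K\ge R^{-26}$. The targets of one family involve different blocks, so all of them receive a point with probability at least $R^{-26(H+1)}$. For different families these events are negatively correlated, by the negative association of the occupation numbers of independent balls in disjoint bins~\cite{DR}. If $N/2$ families survive, the expected number of survivors with all targets hit is at least $R^{12}/2$. By Chebyshev's inequality, there are at least $R^{11}$ of them with probability $1-o(1)$.

Each of these families gains $H+1$ points, so its size exceeds $L_\nu(\omega)$, and they form an $S$-system. Hence $\PP(\mathcal F)\ge\frac12\PP(\mathcal E)-O(n^{-29})$, and~\eqref{eq:F} finishes the proof.
\end{proof}

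\section{Comparison with uniform permutations}\label{sec:proof}

In this section we bound the errors in Lemma~\ref{lem:interp} and deduce Theorem~\ref{th:main}. Let $W_t$ be the set of heights within $5R$ of $\gamma(t)$, for the curve $\gamma$ of some competitive chain. Typically, every $W_t$ is covered by $M=R^{A+2}$ unit intervals. The next lemma says that a point and one of its iterates rarely both belong to $W_t$.

\begin{lemma}\label{lem:cross}
Fix an integer $m\ge1$. Typically, for all $k\ge1$,
$$\int_0^\ell|W_t\cap\varphi_k^{-1}(W_t)|\,dt\le CM^{2m+1}\big(R+\ell^{(1-\tau)^m}\big).$$
\end{lemma}

\begin{proof}
Fix $Z\in\ZZ_k$. Let $T$ be the set of times $t$ for which some $y\in\ell F(Z)$ satisfies $y,\varphi_k(y)\in W_t$. By~\eqref{eq:straight} with $t'=0$, any such $y$ has $|\varphi_k(y)-y|=o(\ell)$, so Lemma~\ref{lem:per}(ii) applies to $y/\ell$.

Let $I$ be a time interval of length $r$, and let $w=C(r^{1-\tau}+R)$. Apply Proposition~\ref{prop:few} at one time in $I$, and then~\eqref{eq:straight}. This gives a set $B$ of at most $M$ numbers such that, whenever $t\in I$ and $y\in W_t$, the difference $y-t$ is within $w$ of $B$.

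Suppose that $y-t$ and $\varphi_k(y)-t$ are within $w$ of $b\in B$ and $b'\in B$, respectively. Then $\varphi_k(y)-y$ is within $2w$ of $b'-b$. By Lemma~\ref{lem:per}(ii), this confines $y$, and hence $t$, to an interval of length $O(w)$ determined by $b$ and $b'$. Thus $T\cap I$ is covered by $M^2$ intervals of length $C(r^{1-\tau}+R)$.

Starting from $I=[0,\ell]$ and iterating $m$ times, we get $|T|\le CM^{2m}(R+\ell^{(1-\tau)^m})$. For each $t\in T$, the set of $y\in\ell F(Z)$ with $\varphi_k(y)\in W_t$ has measure at most $CM/Q_Z$. Now sum over $Z$ using~\eqref{eq:Q}.
\end{proof}

We now fix the parameters. Given $\delta$, choose $h\ge30$ with $q^{10K/h}\le n^{\delta/2}$, and choose $m$ with $(1-\tau)^m\le\delta/2$. The constant $A$ does not depend on $\varepsilon$. So we can take $\varepsilon<\min(\delta/4,1/100)$ small enough for Section~\ref{sec:comp} and for the bound in Lemma~\ref{lem:cross} to be $O(n^{\delta/2})$.

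Write $L=(L_1,\dots,L_d)$. For a bounded function $G$ on $\mathbb Z^d$, let $\osc G(v)$ be the difference between its maximum and its minimum on $v+[-H,H]^d$.

\begin{proposition}\label{prop:deriv}
Uniformly in $s$ and $G$,
$$\Big|\frac{d}{ds}\E G(L(\omega))\Big|\le n^\delta\,\E\osc G(L(\omega))+O(n^{-8}\sup|G|).$$
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:interp} with $\Phi=G\circ L$, and fix $i$. Each of the four sets in the definition of $\Delta_i$, as well as $\omega$, is obtained from $\omega_i''$ by adding points with indices within $4K$ of $i$. A family uses at most $dh$ such points. So the value of $L$ on each of these sets lies in the cube $L(\omega_i'')+[0,dh]^d$. Let $o_i$ be the oscillation of $G$ on this cube. It depends only on $\omega_i''$, and
$$|\Delta_i|\le2o_i,\qquad o_i\le\osc G(L(\omega)).$$

Consider the chains that belong to $\nu$-families in $\omega_i''$ of size at least $L_\nu(\omega_i'')-dh$, for $\nu\le d$. Each has a single gap whose time range contains all the deleted indices. Let $J_i\subset[0,\ell]$ be the set of heights within distance $1$ of the height range of one of these gaps. It also depends only on $\omega_i''$.

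A largest family in any of the four sets restricts to such a family in $\omega_i''$, so it uses no added point with height outside $J_i$. Therefore $\Delta_i(u)=0$ unless $\ell u\in J_i$ and $\ell X_j\in J_i$ for some $j$ with $0<|j-i|\le2K$. The margin of $1$ allows us to replace $Y$'s with $U$'s in this condition.

By Lemma~\ref{lem:ind}, the variables with index within $2K$ of $i$ are independent of $\omega_i''$, up to an error $O(n^{-29})$. For a fixed set $J$, both values lie in $J/\ell$ with probability $|J|^2/\ell^2$ if one of them is a $V$. For $U_i$ and $U_j$, the probability is $|J\cap\varphi_k^{-1}(J)|/\ell$, where $k=|i-j|$. Hence
$$\E\big(|\Delta_i(Y_i)|+|\Delta_i(V_i)|\big)\le C\,\E\Big[o_i\Big(\frac{K|J_i|^2}{\ell^2}+\frac1\ell\sum_{k=1}^{2K}|J_i\cap\varphi_k^{-1}(J_i)|\Big)\Big]+O(n^{-29}\sup|G|).$$

Since $H=2dh$, the chains that define $J_i$ are competitive in $\omega$. By Lemma~\ref{lem:straight}, typically $J_i\subset W_t$ for all $i$ and all $t$ with $|t-t_i|\le1/(2\ell)$. The sum over $i$ of the expression in parentheses is then at most
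$$KM^2+\sum_{k=1}^{2K}\int_0^\ell|W_t\cap\varphi_k^{-1}(W_t)|\,dt=O(Kn^{\delta/2}),$$
by Lemma~\ref{lem:cross}. Outside the typical event this sum is $O(Kn)$, which contributes $O(n^{-8}\sup|G|)$.
\end{proof}

It remains to remove the admissibility condition. Periodic words enter here for the last time.

\begin{lemma}\label{lem:adm}
Let $s\in\{0,1\}$, and let $\lambda$ be the shape of the pattern of $X_1,\dots,X_n$. Typically, for all $\nu\le d$,
$$0\le\lambda_1+\dots+\lambda_\nu-L_\nu(\omega)\le n^\delta.$$
\end{lemma}

\begin{proof}
The first inequality is Greene's theorem. For the second, take $\nu$ disjoint chains with the largest total size. Lemma~\ref{lem:straight} applies to them.

Let $s=1$. If one of the chains is not admissible, some $h+1$ points among $10K$ consecutive indices have heights within $4hR$ of each other. The probability of this is at most $n(10K)^{h+1}(8hR/\ell)^h=O(n^{-10})$.

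Let $s=0$. Delete from each chain every point whose index $i$ is followed in the chain by an index $i+k$ with $k\le10K/h$. What remains is admissible. A deleted point satisfies $|g^k(U_i)-U_i|\le5R/\ell$. By Lemma~\ref{lem:per}(i), its height lies in one of $q^k$ intervals of length $O(R)$, one for each period of length $k$. A chain has $O(R)$ points in each of the corresponding strips. So the number of deleted points is $O(Rq^{10K/h})$, which is less than $n^\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose first that $x$ has law $\mu$. The pattern of the $X_i$ is uniform for $s=1$, and it typically equals $\pi_n$ for $s=0$.

Integrate Proposition~\ref{prop:deriv} over $s$, for a $1$-Lipschitz function $G$ with $\sup|G|=O(n)$. The expectations of $G(L(\omega))$ at $s=0$ and $s=1$ differ by $O(n^\delta)$. By Kantorovich--Rubinstein duality, the two laws of $L(\omega)$ can be coupled with expected distance $O(n^\delta)$. Part (i) follows from Lemma~\ref{lem:adm} by taking successive differences.

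For (ii), take $d=1$ and $\psi(v)=1/(1+e^{-v})$. There is a constant $C_1$ such that the oscillation of $\psi$ on $[v-H,v+H]$ is at most $C_1\psi'(v)$ for all real $v$. So Proposition~\ref{prop:deriv} gives, uniformly in $a\in\mathbb R$,
$$\frac{d}{ds}\E\psi\big(L_1(\omega)-a-C_1n^\delta s\big)\le O(n^{-8}).$$
Integrate over $s$, and note that $\psi(v)$ is within $n^{-8}$ of $0$ or $1$ when $|v|\ge8\log n$. With Lemma~\ref{lem:adm}, we obtain
$$\PP\big(\lambda_1(\sigma_n)\ge v+Cn^\delta\big)\le\PP\big(\lambda_1(\pi_n)\ge v\big)+O(n^{-8})$$
for all $v$. Running the interpolation backwards gives the same inequality with $\pi_n$ and $\sigma_n$ exchanged. Under the quantile coupling, the probability that one variable equals a given integer and the other exceeds it by more than $Cn^\delta+1$ is therefore $O(n^{-8})$. Summing over the $n$ possible values proves (ii), since $\delta$ is arbitrary.

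Finally, let $x$ have any density of bounded variation. By Theorem~\ref{th:mix}, the law of $f^K(x)$ is within $O(n^{-30})$ of $\mu$ in total variation. By Greene's theorem, replacing $x$ with $f^K(x)$ changes each sum $\lambda_1+\dots+\lambda_\nu$ by at most $K$. Both parts follow.
\end{proof}

\section{Examples}\label{sec:ex}

In each of the following cases $x$ is uniform on $[0,1]$, and the conclusions of Theorem~\ref{th:main} and Corollary~\ref{cor:TW} hold.

\begin{enumerate}\renewcommand{\labelenumi}{(\arabic{enumi})}
\item Let $f(x)=\beta x\bmod1$, for any real $\beta>1$. The set of realized permutations depends on $\beta$, but the first two terms of $\E\lambda_1(\pi_n)$ do not. Indeed, the expectations for any two values of $\beta$ differ by $O(n^\delta)$ for every $\delta>0$.

\item Let $f$ have $q\ge2$ increasing affine branches onto $[0,1]$, defined on intervals of lengths $p_1,\dots,p_q$. Then $\pi_n$ records the lexicographic order of the first $n$ suffixes of an infinite word with independent letters of probabilities $p_1,\dots,p_q$.

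\item The tent map $f(x)=1-|2x-1|$ is a mixing expanding map. The logistic map $4x(1-x)$ is not expanding, but it is conjugate to the tent map by the increasing function $x=\sin^2(\pi z/2)$, which preserves patterns. If $x$ is uniform, then $z$ has density $\frac\pi2\sin\pi z$, so the conclusions hold for the logistic map too.
\end{enumerate}

Conjugating by $x\mapsto1-x$ gives the corresponding statements for decreasing subsequences.

We end with two questions that our argument leaves open. The first is whether the error $n^\delta$ in Theorem~\ref{th:main} can be reduced to a power of $\log n$, or even to a constant in part (i). The second is what happens for maps with a neutral fixed point, where the orbit has monotone runs of polynomial length.

\end{document}
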